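\documentclass[preprint,12pt,3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\tn}{\tilde{\nu}}
\newcommand{\dm}{\,d\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\biboptions{sort&compress}

\begin{document}

\begin{frontmatter}
\title{Failure of the Gidas--Spruck theorem for Carnot groups and H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\triangle_X$ be the sum of squares of a system $X$ of H\"ormander vector fields. This paper shows that the critical Sobolev exponent governs neither the Liouville property nor the a priori bounds for the equation $-\triangle_Xu=u^p$. We construct Carnot groups of step three, with homogeneous dimension $Q$, on which bounded positive entire solutions exist for a whole interval of exponents below $\frac{Q+2}{Q-2}$. For homogeneous H\"ormander vector fields, we prove that the classical nonexistence range $p\leq\frac{Q}{Q-2}$ is asymptotically optimal. We also exhibit H\"ormander vector fields for which the subcritical Dirichlet problem in a ball has an unbounded sequence of positive solutions. The proofs combine weighted Sobolev inequalities in high dimension, a determinant form of the uncertainty principle, and a nonlinear inverse iteration.
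\end{abstract}
\end{frontmatter}

\section{Introduction and main results}

Let $X=(X_1,\ldots,X_l)$ be real smooth vector fields on $\R^n$ subject to H\"ormander's condition:
\begin{enumerate}
\item[(H)] For some integer $s_0$, the commutators of $X_1,\ldots,X_l$ of length at most $s_0$ span $\R^n$ at every point.
\end{enumerate}
All vector fields in this paper are divergence free, and we put $\triangle_X=\sum_jX_j^2$. Let $\nu_j(x)$ be the dimension of the span at $x$ of the commutators of length at most $j$, with $\nu_0=0$. The generalized M\'etivier index of a bounded open set $\Omega$ is
\[
\tn=\max_{x\in\overline\Omega}\sum_{j\geq1}j\,\big(\nu_j(x)-\nu_{j-1}(x)\big).
\]
We write $\mathcal H^1_{X,0}(\Omega)$ for the completion of $C_0^\infty(\Omega)$ in the norm $\|u\|_{L^2}+\|Xu\|_{L^2}$.

Chen--Chen--Li \cite[Theorems 1.1 and 1.6]{CCL24} proved that, for $\tn>2$, the space $\mathcal H^1_{X,0}(\Omega)$ embeds into $L^{2\tn/(\tn-2)}(\Omega)$, and embeds compactly into the Lebesgue spaces of smaller exponent. Their motivation came from semilinear Dirichlet problems, of which the model is
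\begin{equation}\label{dir}
-\triangle_Xu=u^p,\quad u>0\quad\text{in }\Omega,\qquad u\in\mathcal H^1_{X,0}(\Omega).
\end{equation}
Their theorems make \eqref{dir} a subcritical variational problem for $1<p<\frac{\tn+2}{\tn-2}$.

For the Laplacian, subcriticality gives much more than the existence of a solution. Gidas--Spruck \cite{GS1} showed that $-\Delta u=u^p$ has no positive solution in $\R^n$ when $1<p<\frac{n+2}{n-2}$. In \cite{GS2} they deduced that the positive solutions of the Dirichlet problem in a smooth bounded domain are uniformly bounded. These results are the basis of the degree theory for non-variational problems and of the universal estimates of Pol\'a\v{c}ik--Quittner--Souplet \cite{PQS}. It is therefore a basic question whether the subelliptic Sobolev exponent plays the same role.

The Liouville problem is posed for vector fields which satisfy, besides (H), the following assumption:
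\begin{enumerate}
\item[(H.1)] There are positive integers $\sigma_1,\ldots,\sigma_n$ such that the maps $\delta_\lambda x=(\lambda^{\sigma_1}x_1,\ldots,\lambda^{\sigma_n}x_n)$ satisfy $X_j(f\circ\delta_\lambda)=\lambda(X_jf)\circ\delta_\lambda$ for all $j$, all $\lambda>0$ and all smooth $f$.
\end{enumerate}
Such systems are called homogeneous H\"ormander vector fields, and $Q=\sum_i\sigma_i$ is their homogeneous dimension. The main examples are the generators of Carnot groups. For $Q>2$, the Sobolev inequality on $\R^n$ holds with exponent $\frac{2Q}{Q-2}$ and has extremals \cite{CCL25}. Hence the Lane--Emden equation
\begin{equation}\label{LE}
-\triangle_Xu=u^p,\quad u>0\quad\text{in }\R^n
\end{equation}
is solvable for $p=\frac{Q+2}{Q-2}$. The analogue of the Gidas--Spruck theorem would assert that it has no solution for $1<p<\frac{Q+2}{Q-2}$.

Nonexistence in the smaller range $1<p\leq\frac{Q}{Q-2}$, even for supersolutions, goes back to Birindelli--Capuzzo Dolcetta--Cutr\`i \cite{BCC} and Capuzzo Dolcetta--Cutr\`i \cite{CC}. On the Heisenberg group, Birindelli--Prajapat \cite{BP} treated cylindrical solutions and Xu \cite{Xu} enlarged the range of exponents. Ma--Ou \cite{MO} then reached the full subcritical range, using a generalization of the Jerison--Lee identity. For Baouendi--Grushin operators we refer to \cite{Mon}. These arguments beyond $\frac{Q}{Q-2}$ depend on the conformal geometry of the particular operator. To our knowledge, the question has remained open for general Carnot groups and for general homogeneous H\"ormander vector fields.

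The purpose of this paper is to answer it in the negative. For positive integers $m$ and $N$, consider the Euclidean space with coordinates
\[
x\in\R^m,\qquad t_\alpha,t'_\alpha,z_\alpha\in\R,\qquad \xi_\alpha,\xi'_\alpha\in\R^m\qquad(1\leq\alpha\leq N),
\]
and the system $X$ consisting of
\begin{equation}\label{fields}
\partial_{x_i},\qquad \partial_{t_\alpha}+x\cdot\nabla_{\xi_\alpha}+|x|^2\partial_{z_\alpha},\qquad \partial_{t'_\alpha}+x\cdot\nabla_{\xi'_\alpha}.
\end{equation}
These are the left-invariant generators of a Carnot group $\mathbb G_{m,N}$ of step three, with homogeneous dimension $Q=m+(4m+5)N$; see Subsection \ref{s41}.

\begin{theorem}[Subcritical entire solutions on Carnot groups]\label{thm1}
Fix $m\geq6000$. For all sufficiently large $N$, equation \eqref{LE} on $\mathbb G_{m,N}$ has a bounded smooth solution for every $p$ with
\begin{equation}\label{range1}
1+\frac{4}{Q-2+N/2}\leq p\leq 1+\frac{4}{Q-2}=\frac{Q+2}{Q-2}.
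\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{thm1} has three immediate consequences.
\begin{enumerate}[(1)]
\item If $u$ solves \eqref{LE}, so does $\lambda^{2/(p-1)}u\circ\delta_\lambda$, whose value at the origin tends to infinity with $\lambda$. Thus positive solutions on $\mathbb G_{m,N}$ obey no universal interior bound for these exponents.
\item Let $\mathbb H$ be any Carnot group of homogeneous dimension less than $N/2$. Solutions lift to $\mathbb G_{m,N}\times\mathbb H$, where the left endpoint of \eqref{range1} is still subcritical. Hence there are counterexamples of every step at least three.
\item Our solutions are constant along parallel affine subspaces of dimension $2N$. At $p=\frac{Q+2}{Q-2}$ they are bounded positive solutions of the Yamabe equation which are not Sobolev extremals. This contrasts with the classification on $\R^n$ \cite{CGS}; for the Heisenberg group see \cite{JL,Li}.
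\end{enumerate}
\end{remark}

We next ask how much of the subcritical range can be lost. For homogeneous H\"ormander vector fields, it is asymptotically everything above the classical exponent $\frac{Q}{Q-2}=1+\frac{2}{Q-2}$.

\begin{theorem}[Asymptotic optimality of the exponent $\frac{Q}{Q-2}$]\label{thm2}
For every $\varepsilon\in(0,2)$ there are positive integers $k,m,N$ with the following property. Let $X$ be the homogeneous H\"ormander system
\begin{equation}\label{martinet}
\partial_{x_i}\quad(1\leq i\leq m),\qquad \partial_{t_\alpha}+|x|^{2k}\partial_{z_\alpha}\quad(1\leq\alpha\leq N)
\end{equation}
on $\R^{m+2N}$, for which $Q=m+(2k+2)N$. Then \eqref{LE} has a bounded smooth solution for every $p$ with
\[
\frac{Q+\varepsilon}{Q-2}\leq p\leq\frac{Q+2}{Q-2}.
\]
\end{theorem}

Finally, we return to the Dirichlet problem. In the next theorem the vector fields, the domain and the exponent all stay fixed along the sequence.

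\begin{theorem}[Failure of subcritical a priori bounds]\label{thm3}
For every $\varepsilon\in(0,2)$ there are $n$ and smooth vector fields $X$ on $\R^n$, satisfying {\rm(H)} with $s_0=3$, with the following property. Let $\Omega$ be the Euclidean unit ball. For every $p$ with
\[
\frac{\tn+\varepsilon}{\tn-2}\leq p<\frac{\tn+2}{\tn-2},
\]
problem \eqref{dir} has a sequence of solutions $u_i\in C^\infty(\Omega)\cap L^\infty(\Omega)$ such that $\|u_i\|_{L^\infty(\Omega)}\to\infty$.
\end{theorem}

\begin{remark}
The dimensions in these theorems are large, and we have not tried to reduce them. Our results do not decide the Liouville problem for general Carnot groups of step two. Garay--Novoa \cite{GN} recently found slightly subcritical entire solutions on the lattice $\mathbb Z^d$. The lattice has a preferred length scale, whereas the equations in Theorems \ref{thm1} and \ref{thm2} are exactly scale invariant.
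\end{remark}

Let us describe the mechanism. We look for solutions which are invariant under a subgroup that is \emph{not} preserved by the dilations. The quotient then has a preferred scale. For \eqref{fields}, the coefficient $|x|^2$ becomes $|x|^2-m$. This function vanishes on the sphere near which the standard Gaussian in $\R^m$ concentrates, so functions living at that scale have unusually small energy. As a result, the subcritical Sobolev quotient has a well as a function of the scale, although its infimum is zero. When $N$ is large, we can estimate this well accurately and keep an iteration inside it.

Several ingredients have classical origins. Schr\"odinger operators with potential $(x^2-b)^2$ entered sub-Riemannian geometry through Montgomery's work \cite{Mo}. Solutions attached to local minima of an effective potential are familiar from del Pino--Felmer \cite{DF} and Ambrosetti--Malchiodi--Ni \cite{AMN}. Our iteration is the nonlinear power method \cite{Boyd}. We confine it to an invariant set, in the spirit of \cite{Moa}, by a weighted estimate of Agmon type \cite{Ag}.

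The paper has three further sections. Section \ref{section2} introduces the quotient operators and proves the uncertainty inequalities. Section \ref{section3} establishes the weighted Sobolev inequalities and a general existence criterion. Section \ref{section4} verifies this criterion in the three situations above.

\emph{\textbf{Notations}}. The letters $c,C$ stand for positive constants that may change from line to line. A function $\psi$ is called normalized if it is real, smooth, compactly supported and $\int\psi^2dx=1$.

\section{Preliminaries}\label{section2}

\subsection{A class of model operators}

Let $a_j:\R^m\to\R^d$ be finitely many smooth maps, and put $A(x)=\sum_ja_j(x)a_j(x)^T$. For $N\geq2$, let $M_N=\R^m\times\R^{N\times d}$. Its points are pairs $(x,y)$, where $y$ is a matrix with rows $y_1,\ldots,y_N\in\R^d$. On $M_N$ we consider the vector fields
\begin{equation}\label{model}
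\partial_{x_i},\qquad Y_{\alpha j}=a_j(x)\cdot\nabla_{y_\alpha},
\end{equation}
and we write $|Yf|^2=\sum_{\alpha,j}|Y_{\alpha j}f|^2$. We impose two assumptions.
\begin{enumerate}
\item[(A1)] The derivatives of the maps $a_j$, from order zero up to some fixed order, span $\R^d$ at every point.
\item[(A2)] There are $c_0>0$ and positive integers $\omega_1,\ldots,\omega_d$ such that, for all $\eta\in\R^d$ and all normalized $\psi$,
\[
\int_{\R^m}\big(|\nabla\psi|^2+\langle A\eta,\eta\rangle\psi^2\big)dx\geq c_0\max_i|\eta_i|^{2/\omega_i}.
\]
\end{enumerate}
By (A1), the system \eqref{model} satisfies (H). We set
\[
D=\sum_i\omega_i,\qquad Q_N=m+ND,\qquad 2^*_N=\frac{2Q_N}{Q_N-2}.
\]

\begin{proposition}[Global Sobolev inequality]\label{sob}
There is a constant $C$, depending only on $m,N,c_0$ and $\omega=(\omega_1,\ldots,\omega_d)$, such that
\[
\|f\|^2_{L^{2_N^*}(M_N)}\leq C\int_{M_N}\big(|\nabla_xf|^2+|Yf|^2\big)dxdy\qquad\forall f\in C_0^\infty(M_N).
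\]
\end{proposition}
\begin{proof}
Take the Fourier transform in $y$, and apply (A2) with each row $\eta_\alpha$ of the dual variable to the real and imaginary parts. By Plancherel's theorem, the right-hand side controls $\|P^{1/2}\hat f\|_{L^2}^2$, where $\hat f$ is the full Fourier transform and
\[
P(\xi,\eta)=|\xi|^2+\max_{\alpha,i}|\eta_{\alpha i}|^{2/\omega_i}.
\]
By homogeneity $|\{P\leq\tau\}|=C\tau^{Q_N/2}$, so $P^{-1/2}\in L^{Q_N,\infty}$. H\"older's inequality in Lorentz spaces bounds $\hat f$ in $L^{r,2}$, where $\frac1r=\frac12+\frac1{Q_N}$. The Hausdorff--Young inequality in Lorentz spaces then bounds $f$ in $L^{r',2}\subset L^{r'}$, and $r'=2_N^*$.
\end{proof}

Let $\mathcal S_d$ be the cone of positive definite symmetric $d\times d$ matrices. For $R\in\mathcal S_d$, define
\[
\rho(R)=\sqrt{\det R},\qquad V(x,R)=\tr\big(A(x)R^{-1}\big),\qquad E(R)=\inf_\psi\int_{\R^m}\big(|\nabla\psi|^2+V(x,R)\psi^2\big)dx,
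\]
where $\psi$ runs over the normalized functions. The \emph{profile} of $A$ is
\[
\Lambda(\rho)=\inf\{E(R)\mid R\in\mathcal S_d,\ \det R=\rho^2\},\qquad\rho>0.
\]

\begin{proposition}\label{profile}
We have
\begin{equation}\label{prof}
\Lambda(\rho)=\inf_\psi\left\{\int|\nabla\psi|^2dx+d\left(\rho^{-2}\det\int A\psi^2dx\right)^{1/d}\right\}.
\end{equation}
Moreover, $R^{-1}$ is bounded on every sublevel set of $E$, and there is $c=c(c_0,\omega)>0$ such that
\begin{equation}\label{crude}
\Lambda(\rho)\geq c\rho^{-2/D}\qquad\forall\rho>0.
\end{equation}
\end{proposition}
\begin{proof}
The matrix $\mathcal G=\int A\psi^2dx$ is positive definite by (A2). The arithmetic-geometric mean inequality gives $\tr(\mathcal GR^{-1})\geq d(\det\mathcal G/\det R)^{1/d}$, with equality when $R$ is a multiple of $\mathcal G$. This proves \eqref{prof}.

Every column $\eta$ of $R^{-1/2}$ satisfies $\langle A\eta,\eta\rangle\leq V$. By (A2), the entries in the $i$-th row of $R^{-1/2}$ have modulus at most $(E(R)/c_0)^{\omega_i/2}$. This bounds $R^{-1}$ and yields $\rho(R)^{-1}\leq d!\,(E(R)/c_0)^{D/2}$.
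\end{proof}

\subsection{Schr\"odinger operators with polynomial potentials}

We shall check (A2) by the following standard form of the uncertainty principle (cf. \cite{Fef}).

\begin{lemma}\label{poly}
Let $P$ be a real polynomial on $\R^m$, let $\psi$ be normalized, and put $\mathcal E=\int(|\nabla\psi|^2+P^2\psi^2)dx$.
\begin{enumerate}[(1)]
\item If $P=\zeta(|x|^2-b)+\eta\cdot x$ with $b\geq0$, then $|\zeta|^{2/3}+|\eta|+\sqrt b\,|\zeta|\leq C(m)\mathcal E$.
\item If $P=\zeta(|x|^{2k}-1)$, then $|\zeta|^{2/(2k+1)}\leq C(m,k)\mathcal E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Tile $\R^m$ by cubes of side $\delta\mathcal E^{-1/2}$. For one of them, say $T$, we have $\int_T\psi^2>0$ and
\[
\int_T(|\nabla\psi|^2+P^2\psi^2)dx\leq\mathcal E\int_T\psi^2dx.
\]
Let $\|\cdot\|_T$ be the $L^2$ norm for the uniform probability measure on $T$, and multiply $\psi$ by a constant so that $\|\psi\|_T=1$. By Poincar\'e's inequality, $\psi$ is within distance $\delta$ of its mean value in this norm. Hence
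\[
\mathcal E^{1/2}\geq\|P\psi\|_T\geq(1-\delta)\|P\|_T-\delta\sup_T|P|.
\]
All norms on polynomials of bounded degree are equivalent. So, for small $\delta$ depending only on $m$ and the degree, we obtain $\sup_T|P|\leq C\mathcal E^{1/2}$, and then $\sup_T|\nabla^jP|\leq C\mathcal E^{(j+1)/2}$ for all $j$. The derivatives of top order give (2), as well as the bound on $|\zeta|^{2/3}$ in (1). The rest of (1) follows from the identity $|\eta|^2+4b\zeta^2=|\nabla P|^2-4\zeta P$.
\end{proof}

\subsection{A determinant uncertainty inequality}

For vectors $e_1,\ldots,e_k\in L^2(\R^m)$, let $G(e_1,\ldots,e_k)=\det(\langle e_i,e_j\rangle)$ be their Gram determinant. The Cauchy--Schwarz inequality for $k$-vectors and Hadamard's inequality give
\begin{equation}\label{gram}
\big(\det(\langle e_i,f_j\rangle)\big)^2\leq G(e_1,\ldots,e_k)\prod_{j=1}^k\|f_j\|_{L^2}^2.
\end{equation}
For normalized $\psi$, we define
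\[
\sigma=\frac{m}{4\int|\nabla\psi|^2dx},\qquad G_1=G\big(x_1\psi,\ldots,x_m\psi,(|x|^2-m)\psi\big),\qquad G_2=G(x_1\psi,\ldots,x_m\psi).
\]
If $\psi^2$ is the standard Gaussian density, the same formulas give
\begin{equation}\label{gauss}
\sigma=1,\qquad G_1G_2=2m.
\end{equation}
The next estimate, of Cram\'er--Rao type, shows that the ratio $G_1G_2/\sigma^{2m+2}$ is larger by a factor of order $m$ at all scales $\sigma\geq2$.

\begin{proposition}\label{det}
If $m\geq8$, $\psi$ is normalized and $\sigma\geq2$, then
\[
G_1G_2\geq\frac{m^2}{40}\,\sigma^{2m+2}.
\]
\end{proposition}
\begin{proof}
Put $I=\int|\nabla\psi|^2dx$, $\bar x=\int x\psi^2dx$, $f_0=\psi$ and $f_i=-2\partial_i\psi$ for $1\leq i\leq m$. For smooth $g$ and $i\geq1$ we have $\langle g\psi,f_i\rangle=\int(\partial_ig)\psi^2dx$. Since $\sum_{i\geq1}\|f_i\|_{L^2}^2=m/\sigma$,
\begin{equation}\label{prod}
\prod_{i=1}^m\|f_i\|_{L^2}^2\leq\sigma^{-m},\qquad\prod_{i=2}^m\|f_i\|_{L^2}^2\leq\Big(\frac{m}{(m-1)\sigma}\Big)^{m-1}\leq e\,\sigma^{1-m}.
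\end{equation}

\noindent\textbf{\emph{Case 1:}} $|\bar x|^2\leq m\sigma/4$. Applying \eqref{gram} with $f_1,\ldots,f_m$ gives $G_2\geq\sigma^m$. Next, pair the vectors defining $G_1$ with $f_1,\ldots,f_m,f_0$. The resulting determinant is
\[
\det\begin{pmatrix}\mathrm{Id}_m&2\bar x\\ \bar x^T&\int|x|^2\psi^2dx-m\end{pmatrix}=\int|x-\bar x|^2\psi^2dx-m-|\bar x|^2.
\]
From $m=\sum_i\langle(x_i-\bar x_i)\psi,f_i\rangle$ we get $\int|x-\bar x|^2\psi^2dx\geq m\sigma$. As $\sigma\geq2$, the determinant is at least $m\sigma/4$. Therefore $G_1\geq m^2\sigma^{m+2}/16$, which suffices.

\noindent\textbf{\emph{Case 2:}} $|\bar x|^2>m\sigma/4$. After a rotation, $\bar x$ lies on the first coordinate axis. Applying \eqref{gram} with $f_0,f_2,\ldots,f_m$ and using \eqref{prod}, we find
\[
G_2\geq e^{-1}|\bar x|^2\sigma^{m-1}\geq\frac{m}{4e}\sigma^m.
\]
Furthermore, $G_1=\tau^2G_2$, where $\tau$ is the distance from $(|x|^2-m)\psi$ to the span of the $x_i\psi$. Thus $\tau=\|(r^2-b)\psi\|_{L^2}$, with $r=|x-x_0|$, for some $x_0\in\R^m$ and $b\in\R$. Put $g=\partial_r\psi+\frac{m-1}{2r}\psi$. Integration by parts in polar coordinates gives
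\[
\|g\|_{L^2}^2=\int(\partial_r\psi)^2dx-\frac{(m-1)(m-3)}4\int\frac{\psi^2}{r^2}dx\leq I,
\]
and
\[
\int r\psi^2dx=-\int(r^2-b)\psi g\,dx\leq\tau\sqrt I,\qquad(m-1)\int\frac{\psi^2}{r}dx=-2\int\psi\,\partial_r\psi\,dx\leq2\sqrt I.
\]
Since $\int r\psi^2dx\int r^{-1}\psi^2dx\geq1$, it follows that $\tau\geq\frac{m-1}{2I}=\frac{2(m-1)}m\sigma\geq\sqrt3\,\sigma$. Consequently
\[
G_1G_2=\tau^2G_2^2\geq\frac{3m^2}{16e^2}\sigma^{2m+2}\geq\frac{m^2}{40}\sigma^{2m+2}.\qedhere
\]
\end{proof}

\section{Weighted Sobolev inequalities and an existence criterion}\label{section3}

Throughout this section, (A1) and (A2) hold and $N\geq d+3$. We put
\[
h=\frac2{N-d-1}\in(0,1],\qquad L_N=\Delta_x+h^2\sum_{\alpha,j}Y_{\alpha j}^2.
\]
The factor $h^2$ is only a normalization, which can be removed by dilating $y$.

\subsection{Reduction to a space of fixed dimension}

The group $O(N)$ acts on $y$ by left multiplication and commutes with $L_N$. The word \emph{invariant} will refer to this action. We regard $\rho,V,E$, and all other functions on $\Sigma=\R^m\times\mathcal S_d$, as invariant functions defined almost everywhere on $M_N$ through $R=y^Ty$. By the Wishart integration formula \cite[Theorem 2.1.14]{Mui}, for each $N\geq d$ there is a constant multiple $\mathfrak m$ of Lebesgue measure on $M_N$ such that
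\begin{equation}\label{wishart}
\int_{M_N}g(x,y^Ty)\dm=\int_\Sigma g\,\rho^{N-d-1}dxdR
\end{equation}
for all measurable $g\geq0$. We denote the norm of $L^s(\mathfrak m)$ by $\|\cdot\|_s$, and set
\[
\|f\|^2=\int_{M_N}\big(|\nabla_xf|^2+h^2|Yf|^2\big)\dm.
\]
For an invariant open set $\Omega\subset M_N$, let $\mathcal D(\Omega)$ be the completion in this norm of the invariant functions in $C_0^\infty(\Omega)$. Its inner product is written $(\cdot,\cdot)$. Proposition \ref{sob} gives $\mathcal D(\Omega)\subset\mathcal D(M_N)\subset L^{2_N^*}$. The usual rules for truncation hold in these spaces (cf. \cite[Propositions 2.8 and 2.9]{CCL24}).

For $w\in C^\infty(\Sigma)$, let $w_R$ be its symmetric gradient with respect to $R$. Then $(Y_{\alpha j}w)_\alpha=2yw_Ra_j$, so
\[
|Yw|^2=\Gamma(w):=4\tr(Aw_RRw_R).
\]
This is a function on $\Sigma$ which does not depend on $N$.

\begin{proposition}\label{reduce}
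If $w\in C_0^\infty(\Sigma)$ and $f=\rho^{-1/h}w$, then
\begin{equation}\label{ground}
\|f\|^2=\int_\Sigma\big(|\nabla_xw|^2+Vw^2+h^2\Gamma(w)\big)dxdR.
\end{equation}
Moreover, put $q=2^*_{d+1}$. Every $f\in\mathcal D(M_N)$ satisfies
\begin{gather}
\int Vf^2\dm\leq\|f\|^2,\qquad\int Ef^2\dm\leq\|f\|^2,\label{hardy}\\
\Big(\int|f|^q\rho^{(q-2)/h}\dm\Big)^{2/q}\leq C_0h^{-2}\|f\|^2,\label{fixed}
\end{gather}
where $C_0$ depends only on $m,c_0,\omega$. In particular, $q$ and $C_0$ are independent of $N$.
\end{proposition}
\begin{proof}
View each $y_\alpha$ as a column vector. Then $Y_{\alpha j}R=a_jy_\alpha^T+y_\alpha a_j^T$ and $Y_{\alpha j}\log\rho=y_\alpha^TR^{-1}a_j$. Differentiating once more,
\[
Y_{\alpha j}^2\log\rho=a_j^TR^{-1}a_j-(y_\alpha^TR^{-1}a_j)^2-(y_\alpha^TR^{-1}y_\alpha)(a_j^TR^{-1}a_j).
\]
As $\sum_\alpha y_\alpha y_\alpha^T=R$, summation gives
\begin{equation}\label{logrho}
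|Y\log\rho|^2=V,\qquad\sum_{\alpha,j}Y_{\alpha j}^2\log\rho=(N-d-1)V=\frac2hV.
\end{equation}
Expanding the square and integrating the mixed term by parts, we get
\[
\int h^2\rho^{-2/h}|Yw|^2\dm=\int|hYf+fY\log\rho|^2\dm=\int\big(h^2|Yf|^2-Vf^2\big)\dm.
\]
Together with \eqref{wishart}, this proves \eqref{ground}. For these $f$, the inequalities \eqref{hardy} follow from \eqref{ground} and the definition of $E$. Proposition \ref{sob} and \eqref{wishart}, both used with $d+1$ in place of $N$, show that
\[
\|w\|_{L^q(\Sigma)}^2\leq C_0\int_\Sigma\big(|\nabla_xw|^2+\Gamma(w)\big)dxdR.
\]
This gives \eqref{fixed}, since the integral there equals $\int_\Sigma|w|^qdxdR$.

By Fatou's lemma, it remains to show that such $f$ are dense in $\mathcal D(M_N)$. They are exactly the invariant smooth functions with compact support in $\{\rho>0\}$. The entry $(R^{-1})_{ii}$ is the inverse square of the distance from the $i$-th column of $y$ to the span of the other columns. This span has codimension at least $3$, so $V$ is locally integrable on $M_N$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For invariant $f\in C_0^\infty(M_N)$, \eqref{logrho} and dominated convergence give $\|f-\chi(\rho/\delta)f\|\to0$ as $\delta\to0$.
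\end{proof}

For $1<p<2_N^*-1$, we define
\begin{equation}\label{param}
\gamma=\frac{p-1}h,\qquad\theta=\frac{p-1}{q-2},\qquad\text{so that}\qquad\theta+\frac{\gamma D}2=\frac{(p-1)(Q_N-2)}4<1.
\end{equation}

\begin{proposition}[Weighted Sobolev inequality]\label{weighted}
For every Borel function $K:(0,\infty)\to[0,\infty)$ and every $f\in\mathcal D(M_N)$,
\[
\int K(\rho)|f|^{p+1}\dm\leq(C_0h^{-2})^{q\theta/2}\,\sup_{\rho>0}\frac{K(\rho)}{\rho^\gamma\Lambda(\rho)^{1-\theta}}\;\|f\|^{p+1}.
\]
As $N\to\infty$, we have $\theta\to0$ and $(C_0h^{-2})^{q\theta/2}\to1$, uniformly for $1<p<2_N^*-1$.
\end{proposition}
\begin{proof}
Write
\[
K|f|^{p+1}=\frac{K}{\rho^\gamma E^{1-\theta}}\,(Ef^2)^{1-\theta}\big(|f|^q\rho^{(q-2)/h}\big)^\theta,
\]
and use $E\geq\Lambda(\rho)$, H\"older's inequality, \eqref{hardy} and \eqref{fixed}. The last assertion holds because $\theta=O(1/N)$ and $h^{-1}\leq N$.
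\end{proof}

\subsection{The existence criterion}

Let $\gamma_0,S_0,S_1,B>0$ and $\beta,\rho_0\in(0,1)$ be constants with
\begin{equation}\label{gap}
S_0<(1-\beta^2)S_1.
\end{equation}
We consider the following two conditions.
\begin{enumerate}
\item[(B1)] $\Lambda(\rho)\geq S_1\rho^{-(1+\beta)\gamma_0}$ for all $\rho\geq1$.
\item[(B2)] There is a nonnegative $w\in C_0^\infty(\Sigma)$, supported in $\{\rho\leq\rho_0\}$, such that
\[
\int_\Sigma w^2=1,\qquad\rho_0^{\gamma_0}\int_\Sigma\big(|\nabla_xw|^2+Vw^2\big)\leq S_0,\qquad|\supp w|+\int_\Sigma\Gamma(w)\leq B.
\]
\end{enumerate}
By \emph{the data} we mean the list $m,\omega,c_0,\gamma_0,\beta,\rho_0,S_0,S_1,B$.

\begin{remark}\label{well}
Conditions \eqref{gap} and {\rm(B2)} hold for suitable $\rho_0,S_0,B$ as soon as
\begin{equation}\label{wellcond}
\rho_*^{\gamma_0}\Lambda(\rho_*)<(1-\beta^2)S_1\qquad\text{for some }\rho_*\in(0,1).
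\end{equation}
Indeed, choose $R_*$ with $\det R_*=\rho_*^2$ and a normalized $\psi$ which nearly realize $\Lambda(\rho_*)$. Replacing $\psi$ by a mollification of $|\psi|$, we may assume $\psi\geq0$. Now take $\rho_0$ slightly larger than $\rho_*$ and $w=\psi(x)\chi(R)$, where $\chi\geq0$ is normalized and supported sufficiently close to $R_*$.
\end{remark}

\begin{proposition}[Existence criterion]\label{crit}
Assume {\rm(A1)}, {\rm(A2)}, {\rm(B1)}, {\rm(B2)} and \eqref{gap}. There is $N_0$, depending only on the data, with the following property. Let $N\geq N_0$ and
\begin{equation}\label{range}
1+h\gamma_0\leq p<\frac{Q_N+2}{Q_N-2}.
\end{equation}
Let $\Omega\subset M_N$ be a connected invariant open set containing the support of $w(x,y^Ty)$. Suppose that $\Omega$ is bounded, or that $\tr A(x)\to\infty$ as $|x|\to\infty$. Then there is a positive function $U\in\mathcal D(\Omega)\cap L^\infty(\Omega)\cap C^\infty(\Omega)$ with
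\[
-L_NU=U^p\quad\text{in }\Omega,\qquad\|U\|_\infty\geq c,
\]
where $c>0$ depends only on the data, $N$ and $p$.
\end{proposition}
\begin{proof}
Note that $\gamma\geq\gamma_0$ by \eqref{range}. Fix $S_0'>S_0$ and $0<S_1'<S_1$ such that
\[
\vartheta:=\frac{S_0'}{(1-\beta^2)S_1'}<1,
\]
and put $H=2/(1-\vartheta)$. For large $N$ the exponent $p$ is so close to $1$ that
\begin{equation}\label{H}
1+\vartheta H^p\leq H.
\end{equation}
We measure the part of a function lying at large scales by
\[
[u]=\Big(\int_{\{\rho>1\}}|u|^{p+1}\phi^2\dm\Big)^{1/(p+1)},\qquad\text{where }\phi=\max\{1,\rho^{\beta/h}\}.
\]

\noindent\textbf{\emph{Step 1: Basic estimates.}}
Let $f\in\mathcal D(\Omega)$. Proposition \ref{weighted}, together with \eqref{crude} and \eqref{param}, gives
\begin{equation}\label{inner}
\int_{\{\rho\leq1\}}|f|^{p+1}\dm\leq C\|f\|^{p+1}.
\end{equation}
For $\rho>1$ we have $\phi^{1-p}=\rho^{-\beta\gamma}$, and (B1) implies $\rho^{-(1+\beta)\gamma}\Lambda(\rho)^{\theta-1}\leq S_1^{\theta-1}$. Hence, for large $N$, Proposition \ref{weighted} also gives
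\begin{equation}\label{outer}
\Big(\int_{\{\rho>1\}}|f|^{p+1}\phi^{1-p}\dm\Big)^{1/(p+1)}\leq\frac{\|f\|}{\sqrt{S_1'}}.
\end{equation}
By H\"older's inequality, it follows that
\begin{equation}\label{pair}
\int_{\{\rho>1\}}|u|^p\phi|f|\dm\leq\frac{[u]^p\|f\|}{\sqrt{S_1'}}.
\end{equation}
In particular, \eqref{inner} and \eqref{pair} yield
\begin{equation}\label{dual}
\int|u|^p|f|\dm\leq C_1\|f\|\qquad\text{whenever }\|u\|_{p+1}=1\text{ and }[u]\leq H,
\end{equation}
with $C_1$ depending only on the data, $N$ and $p$.

Now put $f_0=\rho^{-1/h}w$. By \eqref{ground} and (B2), $\|f_0\|^2\leq S_0\rho_0^{-\gamma_0}+h^2B$. By \eqref{wishart} and H\"older's inequality,
\[
\int f_0^{p+1}\dm=\int_\Sigma w^{p+1}\rho^{-\gamma}\geq\rho_0^{-\gamma_0}B^{-(p-1)/2}.
\]
So, for large $N$, the function $u_0=f_0/\|f_0\|_{p+1}$ satisfies $\|u_0\|^2\leq S_0'$. Since $[u_0]=0$, it belongs to
\[
\mathcal K=\big\{u\in\mathcal D(\Omega)\ \big|\ u\geq0,\ \|u\|_{p+1}=1,\ \|u\|^2\leq S_0',\ [u]\leq H\big\}.
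\]
All the requirements on $N$ made so far depend only on the data. They determine $N_0$, and from now on $N$ and $p$ are fixed.

\noindent\textbf{\emph{Step 2: Inverse iteration preserves $\mathcal K$.}}
Let $u\in\mathcal K$. By \eqref{dual}, there is a unique $v\in\mathcal D(\Omega)$ with
\begin{equation}\label{riesz}
(v,f)=\int u^pf\dm\qquad\forall f\in\mathcal D(\Omega).
\end{equation}
Testing with the negative part of $v$ shows that $v\geq0$.

For $k\geq1$, the function $\phi_k=\min\{\phi,k\}$ is bounded, invariant, locally Lipschitz and independent of $x$. By \eqref{logrho}, $h^2|Y\phi_k|^2\leq\beta^2V\phi_k^2$. In view of \eqref{hardy}, multiplication by $\phi_k$ is bounded on $\mathcal D(\Omega)$, and
\[
(v,v\phi_k^2)=\|v\phi_k\|^2-h^2\int v^2|Y\phi_k|^2\dm\geq(1-\beta^2)\|v\phi_k\|^2.
\]
On the other hand, \eqref{riesz} and \eqref{pair} give
\[
(v,v\phi_k^2)\leq\int_{\{\rho\leq1\}}u^pv\dm+\int_{\{\rho>1\}}u^p\phi\,v\phi_k\dm\leq\|v\|^2+\frac{H^p}{\sqrt{S_1'}}\|v\phi_k\|.
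\]
Therefore
\[
\|v\phi_k\|\leq\frac{\|v\|}{\sqrt{1-\beta^2}}+\frac{H^p}{(1-\beta^2)\sqrt{S_1'}}.
\]
Applying \eqref{outer} to $v\phi_k$ and letting $k\to\infty$, we obtain
\begin{equation}\label{tail}
[v]\leq\frac{\|v\|}{\sqrt{(1-\beta^2)S_1'}}+\frac{H^p}{(1-\beta^2)S_1'}.
\end{equation}
By \eqref{inner} and \eqref{tail}, the number $\lambda=\|v\|_{p+1}$ is finite. From \eqref{riesz} we have $(v,u)=1$ and $\|v\|^2=\int u^pv\dm\leq\lambda$. Thus $\tilde u=v/\lambda$ satisfies
\begin{equation}\label{mono}
\|\tilde u\|^2\leq\frac1\lambda=(\tilde u,u)\leq\frac1{\|v\|^2}\leq\|u\|^2\leq S_0'.
\end{equation}
Dividing \eqref{tail} by $\lambda$ and using \eqref{mono} and \eqref{H}, we find $[\tilde u]\leq\sqrt\vartheta+\vartheta H^p\leq H$. Hence $\tilde u\in\mathcal K$.

Starting from $u_0$, we obtain sequences $u_j\in\mathcal K$ and $\lambda_j>0$ with
\begin{equation}\label{iter}
(u_{j+1},f)=\lambda_j^{-1}\int u_j^pf\dm\qquad\forall f\in\mathcal D(\Omega).
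\end{equation}
By \eqref{mono}, $\|u_{j+1}\|^2\leq\lambda_j^{-1}\leq\|u_j\|^2$. By \eqref{dual} with $f=u=u_j$, we have $\|u_j\|\geq1/C_1$. So $\lambda_j^{-1}$ converges to some $\ell\in[C_1^{-2},S_0']$. Moreover, \eqref{mono} gives
\begin{equation}\label{step}
\|u_{j+1}-u_j\|^2\leq\|u_j\|^2-\|u_{j+1}\|^2\to0.
\end{equation}

\noindent\textbf{\emph{Step 3: Compactness.}}
We claim that $\mathcal K$ is precompact in $L^{p+1}$. For $u\in\mathcal K$ and $T>1$,
\begin{equation}\label{far}
\int_{\{\rho>T\}}u^{p+1}\dm\leq H^{p+1}T^{-2\beta/h}.
\end{equation}
Since $\mathcal K$ is bounded in $L^{2_N^*}$ and $2<p+1<2_N^*$, it suffices to prove precompactness in $L^2(\{\rho\leq T\})$ for each $T$.

After multiplication by cut-off functions, the Rellich--Kondrachov theorem \cite[Theorem 1.6]{CCL24} recalled in the introduction gives precompactness in $L^2_{\rm loc}(M_N)$. This settles the case of bounded $\Omega$. In the other case, \eqref{hardy} gives
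\[
\int_{\{E+V>T'\}}u^2\dm\leq\frac{2S_0'}{T'},
\]
so we only need to check that $\{0<\rho\leq T,\ E+V\leq T'\}$ is bounded. On this set $R^{-1}$ is bounded by Proposition \ref{profile}. As $\det R\leq T^2$, the matrix $R$ is bounded too, and hence so is $y$. Then $T'\geq V\geq c\tr A(x)$ bounds $x$. The claim is proved.

Along a subsequence, $u_j\to u$ strongly in $L^{p+1}$ and weakly in $\mathcal D(\Omega)$, and $u\in\mathcal K$ by lower semicontinuity. By \eqref{iter} and \eqref{step},
\begin{equation}\label{limit}
(u,f)=\ell\int u^pf\dm
\end{equation}
for all invariant $f\in C_0^\infty(\Omega)$. By \eqref{dual}, this extends to all $f\in\mathcal D(\Omega)$. By averaging over $O(N)$, it also holds for all $f\in C_0^\infty(\Omega)$. Thus $U=\ell^{1/(p-1)}u$ is a nonzero nonnegative weak solution of $-L_NU=U^p$.

\noindent\textbf{\emph{Step 4: Properties of the solution.}}
We have $u^{p-1}\in L^s$ with $s=2_N^*/(p-1)>Q_N/2$, so that $2s'<2_N^*$. For $t\geq2$, test \eqref{limit} with $u\min\{u,k\}^{t-2}$, use Proposition \ref{sob}, and let $k\to\infty$. This gives
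\[
\|u\|_{t2_N^*/2}\leq(Ct)^{1/t}\|u\|_{ts'}.
\]
Moser's iteration, started at $ts'=2_N^*$, shows that $u$ is bounded.

Thus $U$ solves a linear H\"ormander equation with a bounded potential. Nonnegative weak solutions of such equations are locally H\"older continuous and satisfy Harnack's inequality \cite{CDG}. Hence $U>0$ in the connected set $\Omega$, and $U^p$ is a smooth function of $U$. The interior Schauder estimates, which gain two derivatives along the vector fields \cite{RS,BB}, now give $U\in C^\infty(\Omega)$ by induction.

Finally, choose $T$ so that the right-hand side of \eqref{far} equals $\frac12$. By \eqref{hardy} and \eqref{crude},
\[
\frac12\leq\int_{\{\rho\leq T\}}u^{p+1}\dm\leq CT^{2/D}S_0'\,\|u\|_\infty^{p-1}.
\]
Together with $\ell\geq C_1^{-2}$, this gives the lower bound for $\|U\|_\infty$.
\end{proof}

\section{Proofs of main results}\label{section4}

\subsection{Proof of Theorem \ref{thm1}}\label{s41}

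We first identify the group. Let $x\in\R^m$ act linearly on the remaining coordinates by
\[
(t_\alpha,\xi_\alpha,z_\alpha,t'_\alpha,\xi'_\alpha)\mapsto\big(t_\alpha,\ \xi_\alpha+t_\alpha x,\ z_\alpha+2x\cdot\xi_\alpha+|x|^2t_\alpha,\ t'_\alpha,\ \xi'_\alpha+t'_\alpha x\big).
\]
This is a representation of the additive group $\R^m$, and $\mathbb G_{m,N}$ is the corresponding semidirect product. The $m+2N$ vector fields \eqref{fields} are left-invariant on it. Their commutators of length two are spanned by the $2mN$ fields $\partial_{\xi_{\alpha i}}+2x_i\partial_{z_\alpha}$ and $\partial_{\xi'_{\alpha i}}$. Those of length three are spanned by the $N$ fields $\partial_{z_\alpha}$, and longer ones vanish. These three families form a basis of the Lie algebra. Hence $\mathbb G_{m,N}$ is a Carnot group of step three, and
\[
Q=(m+2N)+2\cdot2mN+3N=m+(4m+5)N.
\]

\begin{proof}[Proof of Theorem \ref{thm1}]
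Let $d=2m+1$. For a constant $\kappa>0$ to be chosen below, define maps into $\R^d=\R^m\times\R\times\R^m$ by
\[
a_1(x)=\kappa\,(x,\ |x|^2-m,\ 0),\qquad a_2(x)=\kappa\,(0,\ 0,\ x).
\]
Then (A1) holds and $\tr A(x)\to\infty$ as $|x|\to\infty$. For $\eta=(\eta',\zeta,\eta'')$ we have
\[
\langle A\eta,\eta\rangle=\kappa^2\big(\zeta(|x|^2-m)+\eta'\cdot x\big)^2+\kappa^2(\eta''\cdot x)^2.
\]
Lemma \ref{poly}(1) gives (A2), with weight $3$ for $\zeta$ and weight $2$ for the other coordinates. Thus
\[
D=4m+3=2d+1,\qquad Q=m+(D+2)N>Q_N.
\]

Since $A$ is block diagonal, $\det\int A\psi^2dx=\kappa^{2d}G_1G_2$. We choose
\[
\kappa^2=\frac m{4(d+1)}\Big(\frac{40}{4^Dm^2}\Big)^{1/d}.
\]
Then \eqref{prof} becomes
\[
\Lambda(\rho)=\frac m{4(d+1)}\inf_\psi F(\psi,\rho),\qquad F(\psi,\rho)=\frac{d+1}\sigma+d\Big(\frac{40\,G_1G_2}{4^Dm^2\rho^2}\Big)^{1/d}.
\]
If $\sigma\geq2$, Proposition \ref{det} and the arithmetic-geometric mean inequality give
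\[
F(\psi,\rho)\geq\frac{d+1}\sigma+d\Big(\frac{\sigma^{d+1}}{4^D\rho^2}\Big)^{1/d}\geq\frac D4\rho^{-2/D}.
\]
If $\sigma<2$, then $F(\psi,\rho)>\frac{d+1}2>\frac D4$. It follows that $\Lambda(\rho)\geq S_1\rho^{-2/D}$ for all $\rho\geq1$, where $S_1=\frac{mD}{16(d+1)}$. This is (B1) with
\[
\gamma_0=\frac2{D+3},\qquad\beta=\frac3D.
\]

Next, let $\rho_*^2=80\cdot4^{-D}/m<1$. For the Gaussian in \eqref{gauss} we have $F(\psi,\rho_*)=D$. Approximating it by compactly supported functions, we get $\Lambda(\rho_*)\leq4S_1$, and therefore
\[
\rho_*^{\gamma_0}\Lambda(\rho_*)\leq\Big(\frac{5120}m\Big)^{1/(D+3)}S_1.
\]
For $m\geq6000$, Bernoulli's inequality gives
\[
(1-\beta^2)^{D+3}\geq1-\frac{9(D+3)}{D^2}>0.99>\frac{5120}m.
\]
Hence \eqref{wellcond} holds.

None of these choices depends on $N$. As $N\to\infty$,
\[
\frac4{h\gamma_0}=(N-d-1)(D+3)=Q+N-O(1).
\]
Since also $Q>Q_N$, every $p$ in \eqref{range1} satisfies \eqref{range} when $N$ is large. Proposition \ref{crit} with $\Omega=M_N$ provides a bounded positive smooth solution of $-L_NU=U^p$. Define $u$ on $\mathbb G_{m,N}$ by
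\[
u=U(x,y),\qquad\text{where }y_\alpha=\kappa h\,(\xi_\alpha,\ z_\alpha-mt_\alpha,\ \xi'_\alpha).
\]
The three families in \eqref{fields} act on functions of this form as $\partial_{x_i}$, $hY_{\alpha1}$ and $hY_{\alpha2}$, respectively. Consequently $-\triangle_Xu=u^p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

In the two remaining proofs $d=1$. Then $A$ is a scalar, $\rho=|y|$, and $\Lambda(\rho)$ is the bottom of the spectrum of $-\Delta+\rho^{-2}A$.

\begin{lemma}\label{radial}
Let $k\geq1$ and $n_0\geq3$ be integers, and put $D=2k+1$ and $\mu=\frac{n_0-2}2$.
\begin{enumerate}[(1)]
\item Let $W\geq0$ be continuous on $\R^{n_0}$, with $W(x)\geq\frac14|x|^{4k}$ for $|x|\geq2$. Then, for all $\rho\geq1$ and all normalized $\psi$,
\[
\int\big(|\nabla\psi|^2+\mu^2\rho^{-2}W\psi^2\big)dx\geq\frac{\mu^2}4\rho^{-2/D}.
\]
\item Let $\rho_*>0$. If $n_0$ is large enough in terms of $k$ and $\rho_*$, there is a normalized $\psi$ on $\R^{n_0}$ with
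\[
\int\big(|\nabla\psi|^2+\mu^2\rho_*^{-2}(|x|^{2k}-1)^2\psi^2\big)dx<3\mu^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Hardy's inequality, the integral is at least $\mu^2\inf_x(|x|^{-2}+\rho^{-2}W(x))$. The first term in this sum is at least $\frac14\rho^{-2/D}$ when $|x|\leq2\rho^{1/D}$. The second is at least $\frac14\rho^{4k/D-2}=\frac14\rho^{-2/D}$ otherwise.

(2) Fix a normalized $\chi$ on $\R$, supported in $\{r>1\mid r^{2k}-1<\rho_*\}$. Let $\psi$ be the normalized multiple of $|x|^{-(n_0-1)/2}\chi(|x|)$. Then
\[
\int|\nabla\psi|^2dx=\int\Big(\chi'^2+\frac{(n_0-1)(n_0-3)}{4r^2}\chi^2\Big)dr\leq\int\chi'^2dr+\mu^2.
\]
The potential term is at most $\mu^2$, so it suffices that $\mu^2>\int\chi'^2dr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $k$ so that $D=2k+1$ satisfies $2(D+1)/D<2+\varepsilon$. Then choose $\gamma_0\in(\frac1D,\frac2D)$ with $2\gamma_0(D+1)<2+\varepsilon$, and define $\beta\in(0,1)$ by $(1+\beta)\gamma_0=\frac2D$. Fix $\rho_*\in(0,1)$ with $12\rho_*^{\gamma_0}<1-\beta^2$, and take $m=n_0$ as in Lemma \ref{radial}(2).

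We use the single function $a_1(x)=\mu(|x|^{2k}-1)$. Condition (A1) is clear, $A(x)\to\infty$ as $|x|\to\infty$, and (A2) holds with $\omega_1=D$ by Lemma \ref{poly}(2). The two parts of Lemma \ref{radial} give (B1) and \eqref{wellcond}, with $S_1=\mu^2/4$.

We have $Q=m+(D+1)N>Q_N$, and $h\gamma_0(Q-2)\to2\gamma_0(D+1)<2+\varepsilon$ as $N\to\infty$. So, for large $N$, every $p$ in the stated interval satisfies \eqref{range}. Let $U$ be the solution on $M_N$ given by Proposition \ref{crit}. Then
\[
u(x,t,z)=U\big(x,\mu h(z-t)\big)
\]
solves \eqref{LE} for the system \eqref{martinet}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

We now place wells at a sequence of scales tending to zero, and use the fact that $N_0$ in Proposition \ref{crit} depends only on the data.

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $\gamma_0\in(\frac13,\frac23)$ with $6\gamma_0<2+\varepsilon$, and $\beta\in(0,1)$ with $\gamma_1:=(1+\beta)\gamma_0>\frac23$. Fix $\rho_*\in(0,1)$ with $12\rho_*^{\gamma_0}<1-\beta^2$. Take $n_0$ and $\mu$ as in Lemma \ref{radial}(2) with $k=1$. Put $m=n_0+1$ and $S_1=\mu^2/4$, and write $x=(x',s)\in\R^{n_0}\times\R$.

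Let $\chi\in C_0^\infty((-\frac12,\frac12))$ satisfy $\chi(0)=1$, and define
\[
g(\tau)=1-\sum_{j=1}^\infty\chi(\tau-j^2),\qquad b(s)=e^{-1/s^2},\qquad\tilde b(s)=b(s)g(s^{-2}),
\]
with $b(0)=\tilde b(0)=0$. All derivatives of $g$ are bounded, so $b$ and $\tilde b$ are smooth and vanish to infinite order at $0$. On $\R^m\times\R^N$, let $X$ consist of
\[
\partial_{x_1},\ldots,\partial_{x_m},\qquad\big(|x'|^2-b(s)\big)\partial_{y_\alpha},\qquad\tilde b(s)\partial_{y_\alpha}\qquad(1\leq\alpha\leq N).
\]
Commutators of length three produce every $\partial_{y_\alpha}$ at every point. At the origin, the shorter ones span only the $x$-directions. Hence (H) holds with $s_0=3$, and the unit ball has $\tn=m+3N$.

\noindent\textbf{\emph{Step 1: Rescaling.}}
For $i\geq2$, put $r_i=e^{-i^2/2}$ and
\[
b_i(s)=r_i^{-2}b(i^{-1}+r_is),\qquad\tilde b_i(s)=r_i^{-2}\tilde b(i^{-1}+r_is).
\]
We apply Section \ref{section3} to the two functions $\mu(|x'|^2-b_i(s))$ and $\mu\tilde b_i(s)$, for which
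\[
A_i(x)=\mu^2\big((|x'|^2-b_i(s))^2+\tilde b_i(s)^2\big).
\]
They satisfy (A1). By Lemma \ref{poly}(1), applied in $x'$ for each fixed $s$, they satisfy (A2) with $\omega_1=D=3$ and with $c_0$ independent of $i$. In particular, $Q_N=\tn$.

\noindent\textbf{\emph{Step 2: Condition {\rm(B1)}.}}
It suffices to prove the lower bound for the operator $-\Delta_{x'}+\rho^{-2}A_i(\cdot,s)$ for each fixed $s$. Let $\tau=(i^{-1}+r_is)^{-2}\in(0,\infty]$, so that $b_i(s)=e^{i^2-\tau}$. If $\tilde b_i(s)\neq b_i(s)$, then $|\tau-j^2|<\frac12$ for some $j$. Distinguishing $j\geq i$ from $j<i$, we see that one of the following two cases always occurs.

\emph{Case 1:} $b_i(s)\leq2$ or $\tilde b_i(s)=b_i(s)$. Then $A_i\geq\frac{\mu^2}4|x'|^4$ for $|x'|\geq2$. Lemma \ref{radial}(1) gives the lower bound $S_1\rho^{-2/3}\geq S_1\rho^{-\gamma_1}$ for $\rho\geq1$.

\emph{Case 2:} $b_i(s)\geq e^{2i-2}$. Lemma \ref{poly}(1) gives the lower bound $c(\rho^{-2/3}+e^{i}\rho^{-1})$, with $c$ independent of $i$ and $s$. Since $\gamma_1>\frac23$, the first term is at least $S_1\rho^{-\gamma_1}$ for all $\rho$ beyond some $\rho_1$ independent of $i$. For large $i$, the second term is at least $S_1$ on $[1,\rho_1]$.

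Thus (B1) holds for all large $i$.

\noindent\textbf{\emph{Step 3: Condition {\rm(B2)}.}}
For bounded $s$ we have $\tau=i^2+O(i^3r_i)$. So $b_i\to1$ and $\tilde b_i\to0$ locally uniformly, and $A_i\to A_\infty:=\mu^2(|x'|^2-1)^2$ locally uniformly. Multiply the function in Lemma \ref{radial}(2) by a normalized function of $s$ with sufficiently small Dirichlet integral. This shows that the profile of $A_\infty$ is less than $3\mu^2$ at $\rho_*$, so $A_\infty$ satisfies \eqref{wellcond}. Let $w$ be the function given by Remark \ref{well}. Since $w$ has compact support, it also satisfies (B2) for $A_i$ for all large $i$, after a slight increase of $S_0$ and $B$ which preserves \eqref{gap}.

\noindent\textbf{\emph{Step 4: Conclusion.}}
The data are now independent of $i$. As $N\to\infty$, we have $h\gamma_0(\tn-2)\to6\gamma_0<2+\varepsilon$. We may therefore fix one $N\geq N_0$ for which every $p$ in the stated interval satisfies \eqref{range}. Set
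\[
\Phi_i(x',s,y)=\Big(\frac{x'}{r_i},\ \frac{s-i^{-1}}{r_i},\ \frac{\mu hy}{r_i^3}\Big),\qquad\Omega_i=\Phi_i(\Omega).
\]
Each $\Omega_i$ is a bounded invariant ellipsoid, and it contains the support of $w(x,|y|^2)$ when $i$ is large. Proposition \ref{crit} gives positive, bounded and smooth functions $U_i\in\mathcal D(\Omega_i)$ with
\[
-\big(\Delta_x+h^2A_i\Delta_y\big)U_i=U_i^p,\qquad\|U_i\|_\infty\geq c,
\]
where $c>0$ is independent of $i$. Then $u_i=r_i^{-2/(p-1)}U_i\circ\Phi_i$ belongs to $\mathcal H^1_{X,0}(\Omega)$ and solves \eqref{dir}. Finally,
\[
\|u_i\|_{L^\infty(\Omega)}\geq c\,e^{i^2/(p-1)}\to\infty.\qedhere
\]
\end{proof}

\end{document}
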